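\documentclass[12pt]{amsart}
\usepackage{amsfonts, amsmath, amsthm}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\SV}{SurgVol}
\DeclareMathOperator{\LV}{LinkVol}
\DeclareMathOperator{\KV}{KnotVol}
\DeclareMathOperator{\depth}{depth}
\newcommand{\eps}{\varepsilon}

\title[Surgery Volume and Link Volume]{Nearly Linear Bounds on the Surgery Volume and the Link Volume of 3-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every closed orientable 3-manifold is obtained by surgery on a hyperbolic link in $S^3$, and is a 3-fold cover of $S^3$ branched over a hyperbolic knot. We study how large the volume of this link or knot has to be.

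We prove that a closed hyperbolic 3-manifold of volume $V$ is obtained by surgery on a hyperbolic link of volume $O(V^{1+\eps})$, for every $\eps>0$ (Theorem~\ref{thm:surg}). The exponent cannot be less than $1$. The previous bound was quadratic, and for the crossing number of the link a quadratic bound is known to be best possible.

We then show that every Dehn filling of a manifold triangulated with $t$ tetrahedra is a simple 3-fold cover of $S^3$, branched over a hyperbolic knot whose volume is at most $O(t^{1+\eps})$ plus a constant times the length of the continued fractions of the filling slopes (Theorem~\ref{thm:dehn}).
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Two classical theorems describe all closed orientable 3-manifolds by links in $S^3$. In the early 1960s Lickorish~\cite{lickorish} and Wallace~\cite{wallace} showed that each such manifold is obtained by surgery on a link. In 1974 Hilden~\cite{hilden} and Montesinos~\cite{montesinos} showed that each is a simple 3-fold cover of $S^3$ branched over a knot. In both descriptions the link can be made hyperbolic, and its volume then measures the cost of the description.

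Rieck and Yamashita~\cite{RY} studied the resulting invariants of a closed, connected, orientable 3-manifold $M$. The {\it surgery volume}, suggested by Motegi, is
$$\SV(M)=\inf\{\Vol(S^3\setminus L)\mid L \text{ is hyperbolic and } M \text{ is a surgery on } L\}.$$
Arbitrary slopes are allowed, including the trivial one. The {\it link volume} $\LV(M)$ is the infimum of $p\Vol(S^3\setminus L)$ over all $p$-fold covers $M\to S^3$ branched over a hyperbolic link $L$. If only simple covers of degree at most $3$ branched over knots are allowed, the infimum is denoted $\KV_{s,3}(M)$. Thus $\LV(M)\le\KV_{s,3}(M)$. When $M$ is hyperbolic, all three invariants are at least $\Vol(M)$.

How much larger can they be? In~\cite[Section~3]{RY} a finiteness argument gives a function $f$ with $\SV(M)\le f(\Vol(M))$, and it is left open whether $f$ can be linear. The best estimate we know in the literature is quadratic. It comes from the theorem of Costantino and D.~Thurston~\cite{CT} that a hyperbolic manifold of volume $V$ has a surgery diagram with $O(V^2)$ crossings. Counting crossings cannot give more: Lackenby~\cite{lackenby} exhibited manifolds for which every surgery diagram has at least $cV^2$ crossings. We show that the volume of the link behaves quite differently.

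\begin{thm}
\label{thm:surg}
For every $\eps>0$ there is a constant $C_\eps$ so that every closed orientable hyperbolic 3-manifold $M$ satisfies
$$\Vol(M)\le \SV(M)\le C_\eps\Vol(M)^{1+\eps}.$$
\end{thm}

This determines the growth exponent of the optimal function $f$. We do not decide whether $\eps$ can be taken to be $0$, so the question of exact linearity remains open. Theorem~\ref{thm:surg} follows from a statement that does not assume hyperbolicity:

\begin{thm}
\label{thm:parent}
For every $\eps>0$ there is a constant $C_\eps$ with the following property. Let $X$ be a compact, connected, orientable 3-manifold whose boundary is a (possibly empty) union of tori, triangulated with $t$ tetrahedra. Then there is a hyperbolic link in $S^3$ of volume at most $C_\eps t^{1+\eps}$ whose exterior yields $X$ when some of its boundary tori are filled.
\end{thm}

We turn to branched covers. Here the volume of $M$ alone gives no upper bound~\cite{RY2}, and the filling slopes must be taken into account.

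\begin{dfn}
\label{dfn:depth}
Let $T$ be a torus with a preferred slope $\mu$. The {\it depth} of a slope $\alpha$ on $T$ is its distance from $\mu$ in the Farey graph. Up to an additive constant, this is the length of the shortest continued fraction for $\alpha$ in a basis with $\mu=1/0$. For slopes $\alpha=(\alpha_1,\dots,\alpha_n)$ on several tori, $\depth(\alpha)$ is the sum of the depths. For a link, the preferred slopes are the meridians.
\end{dfn}

Rieck and Yamashita proved that $\KV_{s,3}(X(\alpha))\le A+B\depth(\alpha)$, where $X(\alpha)$ is the Dehn filling of $X$ along $\alpha$, $B$ is universal, and $A$ depends on $X$ and the preferred slopes. Their proof does not estimate $A$. We show that $A$ is nearly linear in the size of $X$:

\begin{thm}
\label{thm:dehn}
There is a constant $B$, and for every $\eps>0$ a constant $C_\eps$, so that the following holds. Let $X$ and $t$ be as in Theorem~\ref{thm:parent}. On each boundary torus, let the preferred slope be represented by an embedded cycle of edges. Then for all slopes $\alpha$,
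$$\KV_{s,3}(X(\alpha))\le C_\eps t^{1+\eps}+B\depth(\alpha).$$
\end{thm}

Every closed hyperbolic manifold of volume $V$ is of the form $X(\alpha)$ with $t=O(V)$. So any failure of the link volume to be nearly linear in the volume is caused by short geodesics:

\begin{cor}
\label{cor:thick}
For all $\eps,\delta>0$ there is a constant $C_{\eps,\delta}$ so that every closed orientable hyperbolic 3-manifold $M$ with no closed geodesic shorter than $\delta$ satisfies
$$\Vol(M)<\LV(M)\le\KV_{s,3}(M)\le C_{\eps,\delta}\Vol(M)^{1+\eps}.$$
\end{cor}

The proofs start from the theorem that a 3-manifold bounds a 4-manifold $W$ of nearly linear size. This is due to Chambers, Dotterrer, Manin and Weinberger~\cite{CDMW}, and we use the PL version of Manin and Weinberger~\cite{MW}. It does not by itself give a link in $S^3$: the manifold $W$ has about as many 1-handles and 3-handles as simplices, and they may be attached along an expander graph. We remove the 3-handles using a short cycle basis of a graph, in the way that Freedman and Hastings~\cite{FH} use such bases to kill fundamental groups. We remove the 1-handles by drawing them in diagrams where one segment may pass over any number of strands at unit cost. Such diagrams have many crossings, but their links have small volume. To get branched covers, a version of merge sort converts the surgery link into a union of two unlinks. Altogether these steps lose only powers of a logarithm.

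\bigskip

\noindent{\bf Organization.} Section~\ref{sec:background} collects the results that we quote, together with two combinatorial lemmas. Section~\ref{sec:diagrams} introduces rectangular diagrams and relates their size to hyperbolic volume. Section~\ref{sec:basic} discusses the sharpness of the theorems and lists open questions. Theorems~\ref{thm:surg} and~\ref{thm:parent} are proved in Section~\ref{sec:surg}, and Theorem~\ref{thm:dehn} and its corollary in Section~\ref{sec:dehn}.

\section{Background}
\label{sec:background}

We work in the PL category. Triangulations of 3-manifolds and 4-manifolds are simplicial. The {\it degree} of a triangulation is the largest number of simplices that contain a vertex. Constants in $O(\cdot)$ are universal, except in $O(t^{1+\eps})$, where they depend on $\eps$. Sizes are taken to be at least $2$, so that their logarithms are positive.

\subsection{Triangulations and volume}

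We use Thurston's hyperbolic Dehn filling theorem, the fact that volume decreases under filling, and the following two results. Here $v_3$ is the volume of the regular ideal tetrahedron.

\begin{thm}[Gromov, Thurston {\cite[Section~6.5]{thurston}}]
\label{thm:gromov}
If a finite volume hyperbolic manifold is obtained by filling some boundary tori of a compact 3-manifold triangulated with $t$ tetrahedra, then its volume is at most $v_3t$.
\end{thm}

\begin{thm}[J\o rgensen, Thurston; see~\cite{KR}]
\label{thm:jt}
For every sufficiently small $\delta>0$ there is a constant $K_\delta$ with the following property. In a closed orientable hyperbolic 3-manifold $M$, the exterior of some (possibly empty) link of geodesics shorter than $\delta$ can be triangulated with at most $K_\delta\Vol(M)$ tetrahedra.
\end{thm}

\subsection{Triangulations of bounded degree}

The next theorem is the Main Theorem of~\cite{MW} for oriented PL 3-manifolds, all of which are boundaries by Rokhlin's theorem.

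\begin{thm}[Manin, Weinberger]
\label{thm:mw}
For every $D$ there is $D'$, and for every $\eps>0$ a constant $C=C(D,\eps)$, so that the following holds. A closed oriented 3-manifold triangulated with $n$ tetrahedra and degree at most $D$ is the boundary of a compact oriented triangulated 4-manifold with at most $Cn^{1+\eps}$ simplices and degree at most $D'$.
\end{thm}

In dimension three the degree can be bounded at linear cost. This was observed by Gromov, with a geometric argument that is described in~\cite[Section~2.1]{MW}. We need to keep track of a link, so we give a combinatorial proof.

\begin{lem}
\label{lem:degree}
Let $Y$ be a closed 3-manifold triangulated with $t$ tetrahedra, and $\Lambda$ a link in its 1-skeleton. Then $Y$ has a triangulation of degree $O(1)$, with $O(t)$ tetrahedra, that contains $\Lambda$ in its 1-skeleton.
\end{lem}

\begin{proof}
In this proof cells may be glued to themselves. Call a cell complex {\it bounded} if each cell has $O(1)$ faces and is a face of $O(1)$ cells, counting multiplicity. It suffices to find a bounded complex with $O(t)$ cells, and to subdivide it barycentrically twice.

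The {\it standard subdivision} of a $k$-gon consists of a ring of $2k$ triangles along the boundary and a zigzag triangulation of the inner $k$-gon (a cone, if $k\le2$). It has at most $3k$ triangles and adds two edges at each corner. Applying it to all faces of a trivalent map on $S^2$ gives a triangulation in which all vertices have valence at most $9$.

We claim that any triangulation $S$ of $S^2$ with $m$ triangles and valences at most $9$ extends to a bounded complex on the ball with $O(m)$ cells. If $m\le2000$, take the cone. Otherwise, partition a spanning tree of $S$ into $f$ subtrees, each with between $36$ and $324$ vertices. (Root the tree at a leaf, repeatedly cut off a minimal branch with at least $36$ vertices, and add the remainder to an adjacent piece.) Then $3\le f\le m/36$. The dual edges that cross none of the subtrees form a map with $f$ faces, each a disk with $O(1)$ sides. Prune its vertices of valence one and erase those of valence two. The result is a trivalent map $\Gamma$ with $3f-6$ edges. Its standard subdivision $S'$ has at most $18f\le m/2$ triangles.

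Now interpolate between $S$ and $S'$ by two product layers. The first is $S\times I$, with its top subdivided barycentrically. The second is $\Gamma\times I$, with its bottom subdivided as the top of the first and its top subdivided as $S'$. These layers form a bounded complex with $O(m)$ cells. Repeating with $S'$ proves the claim, since the sizes decrease geometrically.

Take the cell decomposition of $Y$ dual to the triangulation, and give each 2-cell its standard subdivision. The boundary of each 3-cell is now a sphere as in the claim, and these spheres have $O(t)$ triangles in all. Fill each 3-cell with a product collar followed by the complex given by the claim. The link $\Lambda$ meets each 3-cell in at most one arc, which is unknotted, and we may assume that the ends of this arc are vertices. Replace it by an arc that crosses the collar along an edge, follows an embedded edge path on the inner sphere, and crosses the collar again. The new arc is also unknotted, so the pair $(Y,\Lambda)$ is unchanged up to homeomorphism.
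\end{proof}

\subsection{Short cycles in graphs}

The following lemma is due to Rizzi~\cite{rizzi}; see also~\cite{FH}. We include the short proof.

\begin{lem}
\label{lem:cycles}
A connected graph $G$ with $m$ edges has embedded cycles $C_1,\dots,C_r$ of total length $O(m\log m)$, and edges $e_i\subset C_i$, so that $e_i\not\subset C_j$ for $j>i$ and deleting $e_1,\dots,e_r$ leaves a spanning tree.
\end{lem}

\begin{proof}
Suppose that $e_1,\dots,e_{i-1}$ have been deleted and what remains is not a tree. Form its core by repeatedly pruning vertices of valence one. Call a maximal path through vertices of valence two in the core a {\it chain}. Either the core is a single closed chain, or its chains form a graph with all valences at least three. In both cases breadth-first search finds an embedded cycle $C_i$ made of $O(\log m)$ chains. Choose $e_i$ in the longest of these chains, and let $\ell_i$ be its length. Then $C_i$ has length $O(\ell_i\log m)$. Deleting $e_i$ removes the whole chain from the core, so $\sum\ell_i\le m$.
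\end{proof}

\subsection{Simple covers and rational tangles}
\label{subsec:monte}

A simple 3-fold cover of $S^3$ branched over $L$ sends each meridian of $L$ to one of the three transpositions in $S_3$, which we call its {\it color}. The cover is connected exactly when at least two colors occur. We use two standard facts; see~\cite{RY, montesinos2, rolfsen}.

First, suppose that a disk meets $L$ transversely in two points, and that the two meridians, based in the disk, have different colors. Inserting $3k$ half twists in the two strands does not change the covering manifold. This is the {\it Montesinos move}.

Second, the double cover of a ball branched over a rational tangle is a solid torus. This identifies rational tangles with slopes on the boundary torus, and the identification preserves Farey distance. A tangle at distance $d$ from a crossingless one can be drawn with one cup, one cap, and a 3-braid with $d+O(1)$ syllables. A {\it syllable} is a power of a standard generator.

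\subsection{Excellent manifolds}

A compact, connected, orientable 3-manifold with nonempty boundary is {\it excellent} if it is irreducible, boundary irreducible, atoroidal, anannular, and not a ball. By Thurston's hyperbolization theorem, an excellent manifold bounded by tori is hyperbolic. We quote Theorem~1.1 and Lemma~2.1 of~\cite{myers} in the form that we need.

\begin{thm}[Myers]
\label{thm:myers}
Let $X$ be a compact, connected, orientable 3-manifold with no boundary spheres.
\begin{enumerate}
\item Every knot in $X$, and every properly embedded arc, is homotopic (relative to its endpoints) to one whose exterior is excellent.
\item Let $F\subset X$ be a properly embedded two-sided surface, all of whose components have negative Euler characteristic. Let $X'$ be $X$ cut along $F$. Suppose that each component of $X'$ is excellent, and that the copies of $F$ and their complement in $\partial X'$ are incompressible in $X'$. Then $X$ is excellent.
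\end{enumerate}
\end{thm}

If the components of $X'$ are excellent, the incompressibility conditions in (2) hold whenever every boundary curve of a copy of $F$ is nonzero in $H_1(X')$. This is how we will check them.

\section{Rectangular diagrams}
\label{sec:diagrams}

\begin{dfn}
\label{dfn:rect}
A {\it rectangular diagram} is a link diagram made of vertical and horizontal segments, with the horizontal segments at distinct heights, in which each horizontal segment passes either over all the segments it crosses or under all of them. We also allow {\it boxes}. A box replaces three adjacent vertical segments by a 3-braid, in a range of heights that contains no horizontal segment and no other box. Its {\it length} is the number of syllables of the braid. The {\it size} of the diagram is the number of horizontal segments plus the number of boxes.
\end{dfn}

We use the same notion for tangles and graphs. A vertex of a graph is drawn as a small square, with its edges leaving through the top. Any diagram can be made rectangular, by arranging that each horizontal segment has at most one crossing. In general, however, a rectangular diagram of size $m$ can have on the order of $m^2$ crossings.

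A {\it pass} is a braid in which one strand moves across a block of consecutive strands, going over all of them or under all of them. It is drawn with one horizontal segment.

\begin{lem}
\label{lem:plat}
A link with a rectangular diagram of size $m$ is the plat closure of a braid on $O(m)$ strands, given by a word of $O(m)$ letters. Each letter is a pass or one of the original boxes, and each box is used once.
\end{lem}

\begin{proof}
Each horizontal segment is a pass, a small cup followed by a pass, or a pass followed by a small cap. Pull each small cup to the right margin, over the strands at its height, and then down to the bottom. Place higher cups farther to the right, so that no other crossings are created. This costs two passes per cup. In the same way, pull the caps to the left margin and up to the top.
\end{proof}

The next lemma shows that size controls volume, up to a logarithm. The proof uses the segment tree of computational geometry. A bound of the same order for knots given by petal diagrams is reported by Even-Zohar~\cite{EZ}.

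\begin{lem}
\label{lem:volume}
Suppose that a hyperbolic link $L$ has a rectangular diagram of size $m$, whose boxes have total length $d$. Then $\Vol(S^3\setminus L)=O(m\log m+d)$.
\end{lem}

\begin{proof}
Use coordinates $(x,y,z)$, where $y$ is the height and the diagram lies in $z=0$. Put the vertical segments in columns $x=1,\dots,n$, where $n=O(m)$ is a power of two. A {\it dyadic interval} is a set of columns of the form $\{a2^k+1,\dots,(a+1)2^k\}$. Arrange that each box lies in its own dyadic interval of eight columns.

Surround each syllable in each box by a crossing circle, and remove all full twists from it. The exterior of $L$ is a Dehn filling of the exterior of the resulting link $L'$. A box of length $k$ can now be drawn with $O(k)$ horizontal segments inside its eight columns, since a column may carry several disjoint vertical segments. Thus $L'$ has a diagram without boxes, with $O(d)$ such {\it short} horizontal segments and $O(m)$ others.

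For each dyadic interval $I$, draw a round disk $D_I$ in the $(x,z)$-plane, centered on the $x$-axis. Choose them so that $D_{\{i\}}$ is centered at the point $i$, and the two halves of $I$ have disjoint disks in the interior of $D_I$. The circles and the $x$-axis cut the largest disk into $O(n)$ regions, which are hexagons and half-disks. Declare the points $1,\dots,n$ to be vertices.

A horizontal segment from column $i$ to column $j$ is isotopic to an arc at the same height in the front or the back half-plane. Choose this arc to go out from $D_{\{i\}}$ to the smallest $D_I$ containing $i$ and $j$, and then in to $D_{\{j\}}$. It crosses $O(\log n)$ regions, and only $O(1)$ regions if the segment is short.

Take the product of the planar decomposition with an interval of heights. Whenever an arc at height $y$ crosses a region $Q$, cut the prism over $Q$ along $Q\times\{y\}$, and subdivide this new 2-cell by the arc. Each cut adds $O(1)$ edges. Add the outside as one more 3-cell. We obtain a cell decomposition of $S^3$ with $O(m\log m+d)$ edges, each lying on $O(1)$ 2-cells, that contains $L'$ in its 1-skeleton. Its barycentric subdivision therefore has $O(m\log m+d)$ tetrahedra. After two more subdivisions the exterior of $L'$ is a subcomplex. Now apply Theorem~\ref{thm:gromov}.
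\end{proof}

Any link can be made hyperbolic at the same cost:

\begin{prop}
\label{prop:hyp}
Let $L$ be a link with a rectangular diagram of size $m$, whose boxes have total length $d$. Then there are disjoint disks, each meeting $L$ transversely in two points, so that the union of $L$ and their boundaries is a hyperbolic link of volume $O(m\log m+d)$.

If $L$ is the branch set of a connected simple 3-fold cover, the disks can be chosen so that the two meridians in each disk have different colors.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:plat}, $L$ is a plat with $b=O(m)$ cups, and we may assume $b\ge3$. Choose two of the cups. In the colored case choose them with different colors, which is possible because the meridians of the cups generate the link group. Enlarge the first cup in front of all the others, and the second in front of all but the first. The bottom of the diagram now consists of two long nested cups, enclosing $b-2$ small cups and followed by four new passes. The second long cup passes under the first only, so the long cups still have different colors.

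Cut the ball containing this bottom tangle along $b-3$ vertical disks, placed between consecutive small cups. Each disk meets $L$ twice. Each resulting piece is a ball containing a small cup and two long strands, and there are at most four types of pieces. In each type, join the two long strands by a short arc in the plane of the diagram. By Theorem~\ref{thm:myers}(1), this arc is homotopic in the tangle exterior to an arc $a$ so that the exterior $E$ of the tangle together with $a$ is excellent. Thicken $a$ to a narrow disk $\Delta$ that meets $L$ transversely at the two ends of $a$. The homotopy shows that the two meridians in $\Delta$ have different colors.

Consider the exterior of the bottom tangle together with all the circles $\partial\Delta$. Cut it along the vertical disks and the disks $\Delta$, all of which meet it in pairs of pants. The result is a union of copies of the manifolds $E$. In each piece, the two long strands and $a$ form a graph with four legs. The only relation in $H_1(E)$ among the four suitably oriented meridians of the legs is that their sum is zero. Each boundary curve of a pair of pants encloses one or two of the legs, so it is nonzero in $H_1(E)$. By Theorem~\ref{thm:myers}(2), the exterior of the bottom tangle and its circles is excellent.

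Do the same at the top. The braid between the two tangles has a product exterior. So the exterior of the whole link is the union of two excellent manifolds along a $2b$-holed sphere, whose boundary curves are meridians. By Theorem~\ref{thm:myers}(2) it is excellent, and hence hyperbolic.

Finally, fix one rectangular diagram for each type of piece, including the circle $\partial\Delta$. The whole link then has a diagram of size $O(m)$, with the same boxes as $L$. Apply Lemma~\ref{lem:volume}.
\end{proof}

\section{Basic facts and open questions}
\label{sec:basic}

We record some facts about the sharpness of our results. They are not used in the proofs.

\begin{description}
\item[The exponent is optimal] Let $f(V)$ be the supremum of $\SV(M)$ over closed hyperbolic manifolds of volume at most $V$. Cyclic covers of a fixed manifold show that $f(V)\ge cV$ for large $V$. By Theorem~\ref{thm:surg}, $\log f(V)/\log V\to1$. The term $t^{1+\eps}$ in Theorem~\ref{thm:dehn} is optimal in the same sense.
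\medskip
\item[The only source of $\eps$ is Theorem~\ref{thm:mw}] If the 4-manifold used in Section~\ref{sec:surg} has $N$ simplices, our bounds are $O(N\log^2N)$ in Theorem~\ref{thm:parent} and $O(N\log^3N+\depth(\alpha))$ in Theorem~\ref{thm:dehn}.
\medskip
\item[The depth cannot be omitted] If $X$ is hyperbolic with one cusp, then $\LV(X(\alpha))$ is unbounded on every set of slopes of unbounded depth~\cite{RY2}.
\end{description}

In the introduction of~\cite{RY2} it is asked whether, for any number of boundary tori, the link volume of $X(\alpha)$ is also bounded {\it below} by an increasing linear function of $\depth(\alpha)$. This fails even for hyperbolic manifolds, because deep slopes on different tori can cancel.

\begin{prop}
\label{prop:cancel}
There is a cusped hyperbolic manifold $X$ with hyperbolic fillings $X(\alpha^k)$ of bounded link volume, so that the depth of $\alpha^k$ tends to infinity on every cusp.
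\end{prop}

\begin{proof}
By Theorem~\ref{thm:myers}(1) there is a null-homotopic knot $K\subset T^2\times[0,1]$ with hyperbolic exterior $E$. A Seifert surface for $K$ defines an $n$-fold cyclic branched cover $X$ of $T^2\times[0,1]$, which is trivial over the boundary. Fix $n$ large enough that $X$ is hyperbolic, using the orbifold version of the Dehn filling theorem.

Let $s_k$ be the ratio of the $(k+1)$st and $k$th Fibonacci numbers. These slopes converge to an irrational number, so their depths tend to infinity. Filling $T^2\times\{0\}$ along $s_k$ and $T^2\times\{1\}$ along $s_{k+1}$ gives $S^3$. Let $\alpha^k$ consist of the lifts of these two slopes. For large $k$, the manifold $X(\alpha^k)$ is hyperbolic and $K$ becomes a hyperbolic knot in $S^3$ of volume less than $\Vol(E)$. Hence $\LV(X(\alpha^k))<n\Vol(E)$.
\end{proof}

The following questions remain:
\begin{enumerate}
\item Is $f(V)$ linear? Lemmas~\ref{lem:cycles} and~\ref{lem:volume} each cost a logarithm, so a linear version of Theorem~\ref{thm:mw} would not settle this by our method.
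\item Is $\KV_{s,3}(M)$ bounded by a linear function of $\LV(M)$?
\end{enumerate}

\section{Proof of Theorems~\ref{thm:surg} and~\ref{thm:parent}}
\label{sec:surg}

Let $Y$ be a closed, connected, oriented 3-manifold triangulated with $t$ tetrahedra, and let $\Lambda$ be a (possibly empty) link in its 1-skeleton. By Lemma~\ref{lem:degree} and Theorem~\ref{thm:mw}, $Y$ bounds a connected oriented 4-manifold $W$, triangulated with degree $O(1)$ and with
$$N=O(t^{1+\eps})$$
simplices, in which $\Lambda$ is a subcomplex.

\begin{prop}
\label{prop:diagram}
There is a link $L\cup\Lambda_0\subset S^3$ with a rectangular diagram of size $O(N\log N)$ and no boxes, so that an integral surgery on $L$ turns $(S^3,\Lambda_0)$ into $(Y,\Lambda)$.
\end{prop}

\begin{proof}
Call a polyhedron in $W$ {\it tame} if it is a subcomplex of a triangulation in which each simplex of $W$ is a union of $O(1)$ simplices. Since $W$ has bounded degree, a tame configuration has only finitely many combinatorial types near a simplex of $W$. Suppose that we move it by isotopies with pairwise disjoint supports, each meeting $O(1)$ simplices of $W$, and that we use one fixed isotopy for each type. Then the result is again tame. We call such an isotopy {\it local}, and we will use only a fixed number of them.

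\bigskip

\noindent{\bf Step 1: two descriptions of a middle level.} For a simplex $\sigma$ of $W$, let $h_\sigma$ be the star of its barycenter in the second barycentric subdivision. Call $\sigma$ {\it interior} if it is not contained in $Y$. The $h_\sigma$ with $\sigma\subset Y$ form a collar of $Y$, whose inner boundary we denote by $Y'$. The remaining $h_\sigma$ form a handle decomposition of the complement of the collar, in which $h_\sigma$ has index $4-\dim\sigma$; see~\cite[Chapter~6]{RS}.

The balls $h_\sigma\cap Y$ and $h_\sigma\cap Y'$, for $\sigma\subset Y$, are the 3-cells of isomorphic regular cell structures on $Y$ and $Y'$. Coning cell by cell gives a homeomorphism $Y\to Y'$ that takes $\Lambda$ to a tame link. We still call this link $\Lambda$.

Let $Z_1$ be the boundary of the union of the handles of index at most $1$, and $Z$ the boundary of the union of the handles of index at most $2$. Then $Z$ is obtained from $Z_1$ by integral surgery on the tame link $A$ of attaching circles of the 2-handles.

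Seen from the other side, $Z$ is obtained from the disjoint union of $Y'$ and the 3-spheres $\partial h_v$, for interior vertices $v$. For each interior edge one removes two balls and attaches a tube $S^2\times I$. All these balls are disjoint. Move $\Lambda$ off them by a local isotopy, so that $\Lambda\subset Z$.

\bigskip

\noindent{\bf Step 2: a graph and a sphere system.} Choose a tame triangulation of $Z$ in which $\Lambda$ and the middle spheres of the tubes are disjoint subcomplexes. In each component of $Z$ cut along these spheres, choose a spanning tree of the dual 1-skeleton. Add one dual edge crossing each middle sphere. The result is a connected tame graph $G\subset Z\setminus\Lambda$, with $O(N)$ edges and valences at most $4$.

Each added edge $e$ crosses a middle sphere, which we call $S_e$. We also define spheres for the other edges. Choose a root in each of the trees. For a tree edge $e$, take the part of the tree beyond the midpoint of $e$, together with the half-edges and boundary spheres attached to that part. Let $S_e$ be the frontier of a thin regular neighborhood of this set in the cut-open manifold. This frontier is a sphere. Choosing thinner neighborhoods farther from the root makes all the $S_e$ disjoint from each other and from $\Lambda$.

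Thus $S_e$ meets $G$ exactly once, in the edge $e$, and $G$ is the dual graph of the sphere system. Cutting $Z$ along all the $S_e$ and capping with balls gives one copy of $(Y,\Lambda)$ and a collection of 3-spheres.

\bigskip

\noindent{\bf Step 3: from $Z$ to $Y$.} Let $C_1,\dots,C_r$ and $e_1,\dots,e_r$ be given by Lemma~\ref{lem:cycles} for $G$. Let $\gamma_1,\dots,\gamma_r$ be any disjoint knots in a thin regular neighborhood of $G$, so that $\gamma_i$ runs once along each edge of $C_i$ and along no other edge. We claim that any integral surgery on these knots turns $(Z,\Lambda)$ into $(Y,\Lambda)$.

The knot $\gamma_1$ meets $S_{e_1}$ once, and the other knots miss $S_{e_1}$. A regular neighborhood of $S_{e_1}\cup\gamma_1$ is a punctured $S^1\times S^2$, disjoint from $\Lambda$ and from the other knots. Integral surgery on $\gamma_1$ turns it into a ball. Cutting along $S_{e_1}$ and capping with two balls also turns it into a ball. So we may replace the surgery on $\gamma_1$ by this cut, without affecting $\Lambda$ or $\gamma_2,\dots,\gamma_r$.

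The other spheres $S_e$ survive the cut, so we can repeat the argument for $\gamma_2$, $\gamma_3$, and so on. At the end, the dual graph of the remaining spheres is a tree. The manifold is therefore the connected sum of $(Y,\Lambda)$ with 3-spheres. This proves the claim.

\bigskip

\noindent{\bf Step 4: a handlebody in $Z_1$.} The 2-handles meet $Z$ in disjoint solid tori. Push $\Lambda\cup G$ off them by a local isotopy of $Z$, carrying the spheres $S_e$ along. Now
$$\Omega=\Lambda\cup G\cup A$$
is a tame graph in $Z_1$. After another local isotopy, the belt spheres of the 1-handles are transverse to $\Omega$ and miss the vertices of $G$. They cut $Z_1$ into pieces $P$, one for each 4-simplex. Each piece is a 3-sphere with at most five holes.

On each belt sphere, mark a disk containing all the points of $\Omega$. In each piece $P$, join the complementary disks by a tree that misses $\Omega$. Remove a thin neighborhood of this tree and of the complementary disks. What is left is a ball $B_P$, which contains $\Omega\cap P$ and meets the belt spheres in the marked disks. The union $H$ of the balls $B_P$ is a handlebody containing $\Omega$. Making the same choices for pieces of the same type, we get only finitely many types of ball $B_P$, together with the graph in it and its parametrized marked disks.

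Choose a spanning tree in the graph describing how the balls are glued. Call a marked disk {\it special} if it corresponds to an edge outside this tree. We claim that for {\it any} embedding $H\to S^3$, performing $0$-surgery on parallel copies of the boundaries of the special disks, just outside $H$, recovers the pair $(Z_1,H)$.

Indeed, in both manifolds each special disk extends to a sphere, by a disk outside $H$. Cutting along these spheres gives a punctured 3-sphere. In it, $H$ has become a ball that meets each boundary sphere in a disk, so the rest is also a ball. Both manifolds are thus obtained from $H$ by attaching disks along the same curves and then a ball, which proves the claim.

\bigskip

\noindent{\bf Step 5: the diagram.} For each type of ball $B_P$, fix a rectangular diagram in a square, with the marked points lined up along the top side. Place the squares in a row. Join each pair of matching disks by a flat band of parallel strands, which goes up to its own height, crosses over all the strands it meets, and comes down. We parametrize the two sides of a marked disk by mirror images, so that flat bands match them correctly. This embeds $H$ in $S^3$ and gives a rectangular diagram of $\Omega$ of size $O(N)$. Each edge of $G$ uses $O(1)$ horizontal segments.

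Now replace each edge of $G$ by parallel copies, one for each cycle $C_i$ that contains it. In the small square at each vertex of $G$, join the two strands belonging to the same cycle by one overpassing horizontal segment. This draws knots $\gamma_i$ as in Step~3. They use $O(\sum|C_i|)=O(N\log N)$ horizontal segments. Finally, draw a small rectangle around the band of each special disk, using one overpassing and one underpassing horizontal segment.

Let $L$ consist of these rectangles, the link $A$, and the knots $\gamma_i$. Let $\Lambda_0$ be the image of $\Lambda$. Surgery on the rectangles gives $Z_1$ by Step~4. Surgery on $A$ then gives $Z$ by Step~1, and surgery on the $\gamma_i$ gives $(Y,\Lambda)$ by Step~3. All these surgeries are integral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:parent}]
On each boundary torus of $X$ choose an essential embedded cycle of edges $\mu_i$. Attach the cone on $\mu_i$ as a meridian disk, and then cone off the resulting sphere. After subdivision this triangulates $Y=X(\mu_1,\dots,\mu_n)$ with $O(t)$ tetrahedra. The cores of the new solid tori form a link $\Lambda$ in the 1-skeleton, whose exterior is $X$ and whose meridians are the $\mu_i$.

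By Proposition~\ref{prop:diagram}, $X$ is obtained from the exterior of $L\cup\Lambda_0$ by filling the tori around $L$. By Proposition~\ref{prop:hyp}, $L\cup\Lambda_0$ is a sublink of a hyperbolic link of volume $O(N\log^2N)$. Fill the added components along their meridians. Since $\eps$ is arbitrary, the logarithms can be absorbed into $t^{1+\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surg}]
The lower bound holds because filling decreases volume. For the upper bound, fix $\delta$ in Theorem~\ref{thm:jt}. Then $M$ is a filling of a manifold triangulated with $O(\Vol(M))$ tetrahedra, and Theorem~\ref{thm:parent} applies.
\end{proof}

\section{The Link Volume and Dehn Filling}
\label{sec:dehn}

In this section we prove Theorem~\ref{thm:dehn}. We convert surgeries into replacements of rational tangles, as in Montesinos~\cite{montesinos2}. Extra sheets were used to do this for arbitrary surgery diagrams in~\cite{montesinos3, BP}. The surgery curves must be unknotted and unlinked in the extra sheets, and this is usually arranged by changing crossings one at a time. Our diagrams have too many crossings for that, so we first show how to change them in large groups.

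To {\it switch} a pass is to change it from over to under, or from under to over. Suppose that the strands of a braid $\beta$ are given a linear order. The associated {\it layered braid} has the same permutation as $\beta$, and at each of its crossings the earlier strand is in front. It is well defined, since its strands can be placed in distinct parallel planes. We write $\beta\otimes\beta'$ for two braids placed side by side.

\begin{lem}
\label{lem:sort}
Let $\beta$ be a product of $m$ passes on $n$ strands, and fix a linear order on its strands. Then $\beta$ is represented by a word of at most $(6m+2n)\lceil\log_2n\rceil$ passes, which becomes a word for the layered braid when some of its letters are switched.
\end{lem}

\begin{proof}
We induct on $n$, the case $n=1$ being trivial. Let $P$ consist of the first $\lceil n/2\rceil$ strands in the given order, and $Q$ of the rest. Write $\beta=u_1\cdots u_m$ as a product of passes. Deleting the strands of $Q$, respectively $P$, gives words $w_P$ and $w_Q$ for braids $\beta_P$ and $\beta_Q$. These two words have at most $m$ letters together.

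At the level between $u_k$ and $u_{k+1}$, let $\rho_k$ be the braid that slides the strands of $P$ to the left of those of $Q$, passing in front of them. It is a product of at most $n$ passes, and
$$\beta=\rho_0\Big(\prod_{k=1}^m\rho_{k-1}^{-1}u_k\rho_k\Big)\rho_m^{-1}.$$
We examine one factor of the product. In a horizontal plane, picture the points of $P$ on a line slightly in front of the line carrying $Q$. Then $\rho_k$ slides the front line to the left. Suppose that $u_k$ moves a strand $s\in P$ from position $x$ to position $x'$.

If $u_k$ is an overpass, the factor is just the corresponding letter of $w_P$. If it is an underpass, $s$ crosses the back line at $x$, travels behind it to $x'$, and crosses it again. After the front line is slid to the left, this motion becomes five passes of $s$, some possibly empty:
\begin{enumerate}
\item under the strands of $P$, to the gap between $P$ and $Q$;
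\item over the strands of $Q$, to the position among them given by $x$;
\item under the strands of $Q$, to the position given by $x'$;
\item over the strands of $Q$, back to the gap;
\item under the strands of $P$, to its final position.
\end{enumerate}
If we switch the third pass, the middle three cancel, and the remaining two multiply to the corresponding letter of $w_P$. The case $s\in Q$ is symmetric.

Thus the product is a word $v$ of at most $5m$ passes, which can be switched to a word for $\beta_P\otimes\beta_Q$. Let $w_P'$ and $w_Q'$ be the words for $\beta_P$ and $\beta_Q$ given by induction. Then $\beta$ is represented by
$$\rho_0\; v\;(w_P\otimes w_Q)^{-1}\,(w_P'\otimes w_Q')\;\rho_m^{-1}.$$
This word has at most $6m+2n$ letters besides those of $w_P'$ and $w_Q'$, which gives the stated bound. Switch letters in $v$ so that it cancels the next factor, and in $w_P'$ and $w_Q'$ so that they become layered. In the resulting braid, $P$ is in front of $Q$ at every crossing between them. So it is the layered braid.
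\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dehn}]
Let $M=X(\alpha)$. Construct $(Y,\Lambda)$ as in the proof of Theorem~\ref{thm:parent}, taking the $\mu_i$ to be the preferred slopes. Let $J=L\cup\Lambda_0$ be the link of Proposition~\ref{prop:diagram}. Then $M$ is a surgery on $J$, with slopes of depth one on $L$ and total depth $\depth(\alpha)$ on $\Lambda_0$. Put $m=N\log^2N$.

\bigskip

\noindent{\bf Step 1: two unlinks.} By Lemma~\ref{lem:plat}, $J$ is the plat closure of a product of $O(N\log N)$ passes on $O(N\log N)$ strands. Choose one cap on each component of $J$. Traverse the components one after another, each starting at its chosen cap, and order the strands of the braid as they are met. By Lemma~\ref{lem:sort} we may rewrite the braid as a word of $O(m)$ passes that can be switched to the layered braid. Let $J_0$ be the plat closure of the switched word.

Remove the chosen caps from $J_0$, and extend the freed ends up above the plat. We obtain arcs $a_1,\dots,a_p$ in a lower half-space. With the braid drawn in layered form, this tangle is descending: each crossing is first met as an overcrossing. So it is isotopic, relative to its endpoints, to a row of small crossingless cups. In particular $J_0$ is an unlink.

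Suppose that a letter moving a strand $s$ across a block $F$ was switched. The old and new letters differ by the pure braid in which $s$ circles $F$ once. This braid is a full twist on $F\cup s$ times the opposite full twist on $F$. So the switch is undone by $\pm1$ surgeries on two horizontal circles, one around $F\cup s$ and one around $F$.

Let $c_1,\dots,c_q$ be all these circles, placed at distinct heights. Then $q=O(m)$, and $M$ is a surgery on $J_0\cup c_1\cup\dots\cup c_q$. Twisting along the $c_j$ preserves the meridians of the other components, and hence the depths of their slopes. The total depth of the surgery slopes is therefore $O(m)+\depth(\alpha)$.

\bigskip

\noindent{\bf Step 2: the cover.} Draw a rectangle $\Delta_1$ above the plat, so that the arcs $a_i$ end on its bottom side. Draw a tall rectangle $\Delta_2$ to the right of the diagram. Replace each circle $c_j$ by an arc $b_j$ with both ends on the left side of $\Delta_2$, as follows. The arc runs left over all the strands until it has passed those enclosed by $c_j$. It returns under the enclosed strands, and continues over the remaining strands to $\Delta_2$. Each $b_j$ has three horizontal segments, and different arcs occupy disjoint ranges of heights. Closing the arcs $b_j$ along $\partial\Delta_2$ gives back the circles $c_j$, up to isotopy in the complement of $J_0$.

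Cut three copies of $S^3$ along $\Delta_1$ and $\Delta_2$. Reglue them by the permutation $(1\,2)$ across $\Delta_1$ and by $(1\,3)$ across $\Delta_2$. This is a simple 3-fold cover branched over $\partial\Delta_1\cup\partial\Delta_2$. Sheets $2$ and $3$ are balls, which fill the two holes of sheet $1$. So the covering manifold is $S^3$.

The lifts of $a_i$ to sheets $1$ and $2$ form a closed curve $\tilde a_i$, and its lift to sheet $3$ is an arc. Similarly, the lifts of $b_j$ to sheets $1$ and $3$ form a closed curve $\tilde b_j$, and its lift to sheet $2$ is an arc.

By Step~1, the lifts of the $a_i$ to the ball formed by sheet $2$ are simultaneously parallel to segments of $\partial\Delta_1$. This ball is disjoint from the curves $\tilde b_j$. Likewise, the lifts of the $b_j$ to sheet $3$ are simultaneously parallel to segments of $\partial\Delta_2$, since the diagram of $\Delta_2\cup\bigcup b_j$ has no crossings. Sheet $3$ is disjoint from the curves $\tilde a_i$. Push all these arcs into the boundary of sheet $1$. We see that the link formed by the $\tilde a_i$ and $\tilde b_j$ is isotopic to $J_0\cup c_1\cup\dots\cup c_q$.

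A thin regular neighborhood of one of the arcs $a_i$ or $b_j$ is a ball meeting the branch set in a trivial 2-string tangle. Its preimage consists of a solid torus around the closed lift and a ball that maps homeomorphically. Replacing the tangle by a rational tangle performs the corresponding surgery on the solid torus, and replaces the ball by a ball. Making the appropriate replacement for every arc, we exhibit $M$ as a simple 3-fold cover of $S^3$, branched over a link $K_0$.

To draw $K_0$, start with $\partial\Delta_1\cup\partial\Delta_2$, attach a flat band along each arc, and insert one rational tangle in each band. Doubling an arc doubles its number of horizontal segments. By Subsection~\ref{subsec:monte}, $K_0$ has a rectangular diagram of size $O(m)$, whose boxes have total length $O(m)+\depth(\alpha)$.

\bigskip

\noindent{\bf Step 3: making the branch set a knot.} Put $K_0$ in plat form by Lemma~\ref{lem:plat}. At least two colors occur among the cups. So the graph that joins every two cups of different colors is connected. Hence, if the link has more than one component, there are two cups with different colors on different components.

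Move both legs of the first cup over the intervening strands until it is next to the second. Insert three half twists between their adjacent legs, and move the two strands back. The strands that were passed over had their colors conjugated twice by the same transposition, so the legs being twisted do have different colors. This is therefore a Montesinos move. It costs $O(1)$ passes, leaves the colors of the cups unchanged, and merges two components. After $O(m)$ such moves the branch set is a knot $K_1$. Its diagram has size $O(m)$ and the same boxes as before.

\bigskip

\noindent{\bf Step 4: making the knot hyperbolic.} Apply Proposition~\ref{prop:hyp} to $K_1$. We get disjoint disks, each meeting $K_1$ in two points of different colors, whose boundaries form with $K_1$ a hyperbolic link of volume $O(m\log m+\depth(\alpha))$. Insert $3k$ full twists along each disk, and call the result $K$. These are Montesinos moves, so $M$ is a simple 3-fold cover branched over $K$. Full twists do not change the number of components, so $K$ is a knot.

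The exterior of $K$ is obtained from that of the hyperbolic link by filling each added circle along the slope $1/(3k)$. For large $k$, the knot $K$ is therefore hyperbolic and has smaller volume than the link. We conclude that
$$\KV_{s,3}(M)\le3\Vol(S^3\setminus K)=O\big(N\log^3N+\depth(\alpha)\big),$$
with a universal constant. Since $N=O(t^{1+\eps})$ for every $\eps>0$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:thick}]
We may assume that $\delta$ is small enough for Theorem~\ref{thm:jt}. The link in that theorem is then empty, so $M$ has a triangulation with at most $K_\delta\Vol(M)$ tetrahedra. Apply Theorem~\ref{thm:dehn} with $X=M$. The inequality $\Vol(M)<\LV(M)$ is proved in~\cite[Section~4]{RY}.
\end{proof}

\end{document}
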